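\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On the uniqueness of brake-to-syzygy orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We drop $n$ bodies from rest in $\R^{n-1}$ and follow them until they first lie in a hyperplane. Using convexity in the squared mutual distances and a topological argument, we prove for all masses that the energy and the final shape determine the initial shape. In particular, the syzygy map of Moeckel, Montgomery and Venturelli is a homeomorphism onto its image. We also extend to every $n$ Montgomery's theorem that all but one of the three-body solutions with zero angular momentum and negative energy have a syzygy.
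\end{abstract}

\section{Introduction}

A {\it brake orbit} of the Newtonian $n$-body problem is a solution whose velocities all vanish at some instant. It has zero angular momentum and negative energy $-h$. If $U$ is the potential, the motion takes place in the {\it Hill region} $\{U\geq h\}$ and starts on the {\it zero velocity set} $\{U=h\}$.

The simplest examples go back to Euler and Lagrange: a central configuration dropped from rest shrinks homothetically to total collision. Other initial triangles can behave in a very complicated way, as the Pythagorean problem \cite{SP} and the numerical study of collision orbits \cite{TUA} show. Brake orbits also matter for the geometry of the problem. Solutions of energy $-h$ are geodesics of the Jacobi--Maupertuis metric, which vanishes on the zero velocity set, and brake orbits are the geodesics that reach this set \cite{Sei}.

A standard way to organize three-body motions is to record their {\it syzygies}, the instants at which the bodies are collinear. Montgomery proved that syzygies recur along bounded solutions with zero angular momentum \cite{M02}. He then showed that, for zero angular momentum and negative energy, only Lagrange's homothetic solution has none \cite{M07}; binary collisions count as syzygies here. Tsygvintsev \cite{Tsy} obtained syzygies, with explicit time bounds, by Sturm--Liouville methods.

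For $n$ bodies in $\R^{n-1}$ the analogue of a syzygy is a {\it degeneration}, an instant at which the bodies lie in a hyperplane. For four bodies in space this means that they are coplanar. Montgomery \cite{M19} proved that degenerations recur along solutions with zero angular momentum, under the assumption that all the mutual distances stay bounded.

In this paper we are concerned with the first degeneration of a brake orbit. By a {\it shape} we mean a configuration up to isometries, so that a shape has a size. Fix $h>0$. The {\it syzygy map} $\Phi$ sends a nondegenerate shape with $U=h$ to the shape at the first degeneration of its brake orbit. Moeckel, Montgomery and Venturelli \cite{MMV} introduced this map for three bodies. They proved that it is continuous away from the equilateral triangle, and that its image contains a neighborhood of the binary collisions. For an open set of masses they extended it continuously to the equilateral triangle. Their numerical evidence indicated that it is not onto. They also showed that each point of the Hill region is joined to the zero velocity set by a shortest curve, which is a brake orbit; see \cite{M23} for $n$ bodies. These results leave the global structure of the map undetermined, and we know of no later answer to the following question, even for three equal masses.

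\begin{question}\label{q}
Is the syzygy map one-to-one, and what is its image? Which brake orbits are shortest curves to the zero velocity set?
\end{question}

We answer it for all masses and any number of bodies.

\begin{theorem}\label{thm:main}
Consider $n\geq3$ positive masses in $\R^{n-1}$, at energy $-h<0$.
\begin{enumerate}[(a)]
\item The syzygy map is defined at every nondegenerate shape with $U=h$. It is a homeomorphism onto an open subset $\Omega$ of the set of degenerate shapes. It is an analytic local diffeomorphism wherever the final shape is collision-free and spans a hyperplane.
\item The set $\Omega$ contains all degenerate shapes near total collision, and its closure does not meet the zero velocity set. It is given explicitly by \eqref{eq:image} below.
\item Each nondegenerate shape in the Hill region is reached, before the first degeneration, by exactly one brake orbit, up to isometries.
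\item Along a brake orbit with nondegenerate initial shape, the moment of inertia decreases strictly until the first degeneration. The orbit is a shortest curve from the zero velocity set up to that instant, and not beyond it.
\end{enumerate}
\end{theorem}

The same method removes the boundedness assumption from \cite{M19} at negative energy, and extends \cite{M07} to every $n$. Put
\begin{equation}\label{eq:Th}
M=\sum_i m_i,\qquad \mu=\sum_{i<j}m_im_j,\qquad T_h=\pi\sqrt{\frac{\mu^3}{Mh^3}}.
\end{equation}

\begin{theorem}\label{thm:allbutone}
Consider a solution of the $n$-body problem in $\R^{n-1}$ with zero angular momentum and energy $-h<0$. Every closed interval of length $T_h$ in its domain contains a degeneration. If the solution has no degeneration at all, and neither begins nor ends in a partial collision, then it is the homothetic motion of the regular simplex.
\end{theorem}

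A partial collision is itself a degenerate configuration. So, with the convention used for three bodies, the regular tetrahedron gives the only such motion of four bodies in space that is never coplanar.

The method is adapted from Santoprete's uniqueness proofs for trapezoidal and co-circular central configurations \cite{San,San2}. He takes the mutual distances as coordinates, avoids differentiating the Cayley--Menger determinant, shows that every critical point is a nondegenerate minimum, and concludes with a topological argument. We carry this plan over from the potential to the action. The potential is convex in the squared distances, and the Cayley--Menger determinant serves only to tell us when to stop the motion. Until it vanishes, every solution with zero angular momentum is a strict minimum.

Several other ingredients are borrowed. The matrix form of the equations is that of Albouy and Chenciner \cite{AC}, and the Riccati identity in Lemma \ref{lem:hardy} is classical \cite{Cop}. Certifying a global minimum by convexity in squared quantities and a nonnegative quadratic form is familiar from the work of Benguria, Brezis and Lieb \cite{BBL} and of Connelly \cite{Con}. For a recent uniqueness theorem about a different action minimizer, the figure eight, see \cite{Eight}. Our proofs do not depend on any of the cited results.

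Section 2 recalls the equations of motion. In Section 3 we pass to mutual distances and prove the minimizing property. In Section 4 we define the relevant arcs of brake orbits and show that they depend continuously on the initial shape, collisions included. Section 5 contains the proofs of Theorems \ref{thm:main} and \ref{thm:allbutone}. In Section 6 we determine, for three bodies, how the type of the first syzygy depends on the initial triangle.

\section{Brake orbits of the $n$-body problem}

Let $d=n-1$, and let $q_1,\dots,q_n\in\R^d$ be the positions of the bodies, with center of mass at the origin. Each Cartesian coordinate of the configuration is a vector in the space $\{\xi\in\R^n:\sum m_i\xi_i=0\}$. We give this space the inner product $\sum m_i\xi_i\eta_i$ and identify it with $\R^d$ by an orthonormal basis. A configuration is then a $d\times d$ matrix $X$, with one column for each coordinate. It is degenerate exactly when $\det X=0$. Isometries act by $X\mapsto XR$ with $R\in O(d)$.

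Let $e_{ij}\in\R^d$ represent the linear form $\xi\mapsto\xi_i-\xi_j$, and put $\langle X,Z\rangle=\tr (X^TZ)$. The mutual distances, the moment of inertia and the potential are
\[
r_{ij}=|X^Te_{ij}|,\qquad I=|X|^2,\qquad U=\sum_{i<j}\frac{m_im_j}{r_{ij}},
\]
with $U=+\infty$ at collisions. Newton's equations read
\begin{equation}\label{eq:newton}
\ddot X=\nabla U(X)=-AX,\qquad A=\sum_{i<j}\frac{m_im_j}{r_{ij}^3}\,e_{ij}e_{ij}^T .
\end{equation}
The identity $\sum_{i<j} m_im_jr_{ij}^2=MI$ says that $\sum_{i<j} m_im_je_{ij}e_{ij}^T=M\,\Id$. Hence the symmetric matrix $A$ is positive definite. Also $\langle X,AX\rangle=U$, so $\nabla U$ never vanishes.

The angular momentum is $X^T\dot X-\dot X^TX$. Along a solution of energy $-h$ we have
\begin{equation}\label{eq:LJ}
\tfrac12|\dot X|^2=U-h,\qquad \ddot I=|\dot X|^2-2h .
\end{equation}
If the configuration converges at a finite end of the maximal interval of existence, its limit is a collision, since otherwise the solution could be continued.

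Let $X_*$ be a regular simplex with unit sides, so that $|X_*|^2=\mu/M$. Then $\rho(t)X_*$ is a solution exactly when $\ddot\rho=-M/\rho^2$. At energy $-h$ this motion goes from total collision to total collision in time $T_h/\sqrt2$, and it belongs to the Sobolev space $H^1$.

The {\it action} of a path $Z\in H^1([a,b])$ is
\[
\cA(Z)=\int_a^b\Big(\tfrac12|\dot Z|^2+U(Z)-h\Big)dt .
\]
The {\it length} of a rectifiable curve in the Hill region is $\int\sqrt{2(U-h)}\,d\sigma$, where $\sigma$ is Euclidean arc length in the space of matrices. For a solution of energy $-h$, both the action and the length equal $\int|\dot X|^2dt$.

\section{The action in terms of distances}

The shape of $X$ is described by the matrix $B=XX^T$. Two configurations have the same $B$ exactly when they differ by an element of $O(d)$. The squared distances
\[
s_{ij}=r_{ij}^2=e_{ij}^TBe_{ij}
\]
are linear coordinates on the space of symmetric matrices. Shapes fill the cone $\cC$ of positive semidefinite matrices. Up to a constant factor $\det B$ is the Cayley--Menger determinant, and the degenerate shapes form the boundary $\partial\cC$.

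The function $s\mapsto s^{-1/2}$ is strictly convex. Therefore, if $X$ is collision-free and $A=A(X)$, every configuration $Z$ satisfies
\begin{equation}\label{eq:convex}
U(Z)\geq U(X)-\tfrac12\big(\langle Z,AZ\rangle-\langle X,AX\rangle\big),
\end{equation}
with equality only if $Z$ and $X$ have the same shape. To use this inequality along a solution we need to control its quadratic term.

\begin{definition}
A solution $X$ is {\it disconjugate} on an open interval if the equation
\begin{equation}\label{eq:riccati}
\dot S+S^2+A(X(t))=0
\end{equation}
has a solution $S(t)$, with values in the symmetric matrices, on the whole interval.
\end{definition}

Suppose that $Y(t)$ is invertible, that $\ddot Y=-AY$, and that $Y^T\dot Y$ is symmetric. Then $S=\dot YY^{-1}$ is symmetric and solves \eqref{eq:riccati}. Taking $Y=X$, we see that {\it a solution with zero angular momentum is disconjugate on any interval without degenerations.}

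\begin{lemma}\label{lem:hardy}
Let $X$ be disconjugate on a bounded interval $(a,b)$. Then every $\eta\in H^1_0(a,b)$, with vector or matrix values, satisfies
\begin{equation}\label{eq:hardy}
\int_a^b\langle\eta,A\eta\rangle\,dt\leq\int_a^b|\dot\eta|^2dt .
\end{equation}
If the energy of $X$ is $-h$, then $b-a\leq T_h$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:riccati} gives
\[
|\dot\eta|^2-\langle\eta,A\eta\rangle=|\dot\eta-S\eta|^2+\frac{d}{dt}\langle\eta,S\eta\rangle .
\]
This proves \eqref{eq:hardy} for smooth $\eta$ with compact support. The general case follows by density and Fatou's lemma.

Now take $\eta=fX_*$ with $f=\sin\big(\pi(t-a)/(b-a)\big)$. By Jensen's inequality and \eqref{eq:LJ},
\[
\langle X_*,AX_*\rangle=\sum_{i<j}\frac{m_im_j}{r_{ij}^{3}}\geq \frac{U^3}{\mu^2}\geq\frac{h^3}{\mu^2}.
\]
Thus \eqref{eq:hardy} yields $h^3/\mu^2\leq(\mu/M)\,\pi^2/(b-a)^2$, which is the stated bound.
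\end{proof}

\begin{proposition}\label{prop:min}
Let $X\in H^1([a,b])$ be a disconjugate solution on $(a,b)$, possibly with collisions at $a$ and $b$. If $Z\in H^1([a,b])$ has the same endpoints as $X$, then $\cA(Z)\geq\cA(X)$. Equality holds only if $Z(t)$ and $X(t)$ have the same shape for all $t$.
\end{proposition}

\begin{proof}
By conservation of energy, $\langle X,AX\rangle=U(X)$ is integrable. Equation \eqref{eq:newton} gives
\begin{equation}\label{eq:weak}
\int_a^b\langle\dot X,\dot\eta\rangle\,dt=\int_a^b\langle AX,\eta\rangle\,dt
\end{equation}
for smooth $\eta$ with compact support. By the Cauchy--Schwarz inequality and \eqref{eq:hardy},
\[
\Big(\int_a^b|\langle AX,\eta\rangle|\,dt\Big)^2\leq\int_a^bU(X)\,dt\,\int_a^b|\dot\eta|^2dt .
\]
Hence \eqref{eq:weak} holds for all $\eta\in H^1_0$.

Take $\eta=Z-X$. Inequality \eqref{eq:convex} becomes
\[
U(Z)-U(X)\geq-\langle AX,\eta\rangle-\tfrac12\langle\eta,A\eta\rangle .
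\]
Adding the kinetic terms and using \eqref{eq:weak} and \eqref{eq:hardy}, we obtain
\[
\cA(Z)-\cA(X)\geq\frac12\int_a^b\big(|\dot\eta|^2-\langle\eta,A\eta\rangle\big)dt\geq0 .
\]
If the actions are equal, then \eqref{eq:convex} is an equality for almost every $t$. By continuity the shapes agree for all $t$.
\end{proof}

\section{Brake-to-syzygy orbits}

From now on $h>0$ is fixed. We regard $U$ as a continuous function from $\cC$ to $(0,+\infty]$, and define the closed sets
\[
\cH=\{B\in\cC: U(B)\geq h\},\qquad \cZ=\{B\in\cC:U(B)=h\}.
\]
Note that $\cH$ contains all collision shapes. Let $\cZ^\circ$ be the set of nondegenerate shapes in $\cZ$, and let $\cH^\circ$ be the set of nondegenerate shapes with $U>h$. Each ray in the interior of $\cC$ meets $\cZ^\circ$ once, transversally. So $\cZ^\circ$ is an analytic hypersurface homeomorphic to an open ball, and $\cH^\circ\approx\cZ^\circ\times(0,1)$ is open and connected. Moreover $\cZ^\circ$ is dense in $\cZ$, and $\cH^\circ$ is dense in $\cH$.

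It is useful to treat degenerate initial shapes together with the others. Let $B_0\in\cZ$, choose $X_0$ with $X_0X_0^T=B_0$, and let $X$ be the solution with $X(0)=X_0$ and $\dot X(0)=0$. It is even in $t$, and its maximal interval is $(-\tau,\tau)$ for some $\tau\leq\infty$. Along it, $A(t)$ depends only on $B_0$. Define $Y$ by
\[
\ddot Y=-A(t)Y,\qquad Y(0)=\Id,\qquad \dot Y(0)=0 .
\]
Then $X=YX_0$. The matrix $Y^T\dot Y-\dot Y^TY$ is constant, hence zero.

\begin{definition}
The {\it focal time} $T=T(B_0)$ is the first zero of $\det Y$ in $(0,\tau)$, or $\tau$ if there is no such zero. The part of the orbit between the times $0$ and $T$ is the {\it fall} from $B_0$.
\end{definition}

The solution $X$ is disconjugate on $(-T,T)$, with $S=\dot YY^{-1}$. By Lemma \ref{lem:hardy}, $0<T\leq T_h/2$. Applying \eqref{eq:hardy} to even functions, we also get
\begin{equation}\label{eq:hardy2}
\int_0^t\big(|\dot\eta|^2-\langle\eta,A\eta\rangle\big)ds\geq0
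\quad\text{if } t\leq T,\ \eta\in H^1([0,t]),\ \eta(t)=0 .
\end{equation}

\begin{lemma}\label{lem:fall}
Along a fall, $\dot I<0$ on $(0,T)$. The path $X$ extends to an element of $H^1([0,T])$, and
\begin{equation}\label{eq:holder}
|X(t)-X(s)|\leq\sqrt{hT_h}\;|t-s|^{1/2}\qquad(0\leq s,t\leq T).
\end{equation}
The configuration $X(T)$ is degenerate.
\end{lemma}

\begin{proof}
We have $S(0)=0$ and $\dot S\leq-A<0$. So $S$ is negative definite on $(0,T)$, and $\dot I=2\langle X,SX\rangle<0$ there. By \eqref{eq:LJ},
\[
\int_0^t|\dot X|^2ds=\dot I(t)+2ht\leq 2hT\leq hT_h .
\]
This gives the extension and \eqref{eq:holder}. If $T<\tau$, then $X(T)=Y(T)X_0$ is singular. If $T=\tau$, then $X(T)$ is a collision, so $X(T)^Te_{ij}=0$ for some pair.
\end{proof}

In particular, for $B_0\in\cZ^\circ$ the focal time is the time of the first degeneration. We collect all the falls into one map:
\[
\cF=\{(B_0,t): B_0\in\cZ,\ 0\leq t\leq T(B_0)\},\qquad \Theta(B_0,t)=X(t)X(t)^T .
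\]
By \eqref{eq:LJ}, $\Theta$ takes values in $\cH$. The syzygy map is the restriction to $\cZ^\circ$ of
\[
\Phi:\cZ\to\partial\cC,\qquad\Phi(B_0)=\Theta(B_0,T(B_0)).
\]

\begin{lemma}\label{lem:cont}
The function $T$ is continuous on $\cZ$. The map $\Theta:\cF\to\cH$ is continuous and proper.
\end{lemma}

\begin{proof}
Let $B_k\to B_0$ in $\cZ$, and take the square roots of these matrices as initial configurations. The corresponding $X_k,A_k,Y_k$ converge to $X,A,Y$ uniformly on compact subsets of $[0,\tau)$. It follows that $\liminf T(B_k)\geq T=T(B_0)$.

Suppose that, along a subsequence, $T(B_k)\geq t'$ for some $t'>T$. There are two cases.

If $T=\tau$, apply \eqref{eq:hardy2} to $X_k$ with $\eta=f\,\Id$, where $f=1$ on $[0,T]$ and $f$ decreases linearly to $0$ at $t'$. This gives $\int_0^T\tr A_k\,ds\leq d/(t'-T)$. By Fatou's lemma, $\tr A$ is integrable on $[0,T)$. However, some pair collides at time $T$, so \eqref{eq:holder} gives $\tr A\geq c\,(T-s)^{-3/2}$ with $c>0$. This is a contradiction.

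If $T<\tau$, we may assume that $t'<\tau$. Passing to the limit in \eqref{eq:hardy2}, we find that
\[
Q(\eta)=\int_0^{t'}\big(|\dot\eta|^2-\langle\eta,A\eta\rangle\big)ds
\]
is nonnegative on the functions that vanish at $t'$. Choose $v\neq0$ with $Y(T)v=0$. Put $\eta=Yv$ on $[0,T]$ and $\eta=0$ on $[T,t']$. Integration by parts gives $Q(\eta)=0$. So $\eta$ minimizes $Q$, and it solves $\ddot\eta=-A\eta$ on $(0,t')$. Since it vanishes on an interval, it is identically zero. This contradicts $\eta(0)=v$.

Thus $T$ is continuous, and $\cF$ is closed in $\cZ\times\R$. Let $(B_k,t_k)\to(B_0,t)$ in $\cF$. We have $X_k(s)\to X(s)$ for $s=0$ and for every $s<t$. As the constant in \eqref{eq:holder} does not depend on $k$, it follows that $X_k(t_k)\to X(t)$. Hence $\Theta$ is continuous.

Finally, by \eqref{eq:holder} and $t\leq T_h/2$, a bound on $\Theta(B_0,t)$ gives a bound on $(B_0,t)$. So $\Theta$ is proper.
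\end{proof}

\section{Uniqueness of brake-to-syzygy orbits}

We now prove the two theorems. Proposition \ref{prop:min} compares paths of equal duration, whereas two falls of the same energy may take different times. Lemma \ref{lem:compare} overcomes this difficulty and shows that $\Theta$ is one-to-one. A topological argument then shows in Proposition \ref{prop:homeo} that $\Theta$ is onto. Lemmas \ref{lem:length} and \ref{lem:nondeg} deal with lengths and with the differential of $\Phi$.

\begin{lemma}\label{lem:compare}
Let $(B_0,t)\in\cF$, and let $X$ be the fall from $B_0$ restricted to $[0,t]$. Let $Z\in H^1([0,t'])$ be a path in the Hill region with $U(Z(0))=h$, whose final shape is $\Theta(B_0,t)$. Then $\cA(Z)\geq\cA(X)$.

If equality holds and $Z$ is a solution on $[0,t')$ with $\dot Z(0)=0$, then $t'=t$ and $Z(0)$ has shape $B_0$.
\end{lemma}

\begin{proof}
The integrand of $\cA$ is nonnegative in the Hill region. It vanishes on a path resting in the zero velocity set. It has positive integral on every arc of a solution in the Hill region, because $\nabla U\neq0$. This settles the case $t=0$.

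Let $t>0$. After an isometry we have $Z(t')=X(t)$. Define
\[
W(s)=Z\big(\max\{s+t'-t,\,0\}\big),\qquad 0\leq s\leq t .
\]
If $t'>t$, this discards the beginning of $Z$. If $t'<t$, it lets the bodies wait at $Z(0)$ before following $Z$. In both cases $\cA(W)\leq\cA(Z)$. Proposition \ref{prop:min}, applied to the even extensions of $X$ and $W$ to $[-t,t]$, gives $\cA(X)\leq\cA(W)$.

Suppose that $\cA(Z)=\cA(X)$ and that $Z$ is a solution. Then $W$ and $X$ have the same shape at all times. We cannot have $t'<t$, because $I$ is strictly decreasing along $X$. We cannot have $t'>t$, because the discarded arc would have positive action. So $t'=t$ and $W=Z$.
\end{proof}

\begin{proposition}\label{prop:homeo}
The map $\Theta:\cF\to\cH$ is a homeomorphism.
\end{proposition}

\begin{proof}
Suppose that $\Theta(B_1,t_1)=\Theta(B_2,t_2)$. Lemma \ref{lem:compare} applies to the two arcs in either order, so their actions are equal. Its second part gives $(B_1,t_1)=(B_2,t_2)$. Thus $\Theta$ is one-to-one.

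Let $\cF^\circ=\{(B_0,t): B_0\in\cZ^\circ,\ 0<t<T(B_0)\}$. By Lemma \ref{lem:cont}, this is a manifold of the same dimension as $\cH^\circ$. We claim that
\begin{equation}\label{eq:preimage}
\Theta^{-1}(\cH^\circ)=\cF^\circ .
\end{equation}
Indeed, on $\cF^\circ$ the matrix $X=YX_0$ is invertible, and $U>h$ because $\dot I\neq0$. Outside $\cF^\circ$, either $t=0$ and $U=h$, or else $X(t)$ is degenerate.

By invariance of domain, $\Theta(\cF^\circ)$ is open in $\cH^\circ$. Since $\Theta$ is proper, its image is closed, so by \eqref{eq:preimage} the set $\Theta(\cF^\circ)$ is also closed in $\cH^\circ$. As $\cH^\circ$ is connected, $\Theta(\cF^\circ)=\cH^\circ$. The image of $\Theta$ is therefore closed and dense in $\cH$, so $\Theta$ is onto. A proper continuous bijection between these metric spaces is a homeomorphism.
\end{proof}

\begin{lemma}\label{lem:length}
Let $X$ be the brake orbit from $B_0\in\cZ$. If $t\leq T(B_0)$, then $X|_{[0,t]}$ is a shortest curve from the zero velocity set to $X(t)$. If $T(B_0)<t<\tau$, it is not.
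\end{lemma}

\begin{proof}
Let $t\leq T(B_0)$. Consider a rectifiable curve of finite length in the Hill region, going from the zero velocity set to $X(t)$. Along it $U$ is finite for almost every $\sigma$. For $\varepsilon>0$, traverse the curve with speed $v=\sqrt{2(U-h)+\varepsilon}$. This takes finite time and gives a path $Z$ with $\int|\dot Z|^2dt=\int v\,d\sigma<\infty$. By Lemma \ref{lem:compare},
\[
\cA(X|_{[0,t]})\leq\cA(Z)=\int\frac{v^2/2+U-h}{v}\,d\sigma\leq\int v\,d\sigma .
\]
The left side is the length of $X|_{[0,t]}$. As $\varepsilon\to0$, the right side tends to the length of the given curve.

Now let $T(B_0)<t<\tau$. By Proposition \ref{prop:homeo}, the shape of $X(t)$ is $\Theta(B',t')$ for some $(B',t')\in\cF$. This pair differs from $(B_0,t)$, which is not in $\cF$. By Lemma \ref{lem:compare}, the corresponding arc of the fall from $B'$ is strictly shorter than $X|_{[0,t]}$. After an isometry it ends at $X(t)$.
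\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $B_0\in\cZ^\circ$, and suppose that $X(T)$ is collision-free and has rank $d-1$. Then $\Phi$ is an analytic local diffeomorphism at $B_0$.
\end{lemma}

\begin{proof}
Let $v$ span the kernel of $Y(T)$. The vector $\dot Y(T)v$ is nonzero, since $Yv$ is a nonzero solution of a linear equation. It is orthogonal to the range of $Y(T)$, since $Y^T\dot Y$ is symmetric. Hence $\det Y$ has a simple zero at $T$. By the implicit function theorem and Lemma \ref{lem:cont}, $T$ and $\Phi$ are analytic near $B_0$. Near $\Phi(B_0)$ the set $\partial\cC$ is a manifold of the same dimension as $\cZ^\circ$. So it suffices to show that $d\Phi$ is injective.

Take a smooth family $X_\varepsilon$ of brake orbits of energy $-h$, with focal times $T_\varepsilon$ and with $X_\varepsilon=X$ at $\varepsilon=0$. Suppose that the derivative of the final shape vanishes at $\varepsilon=0$. On the manifold of matrices of rank $d-1$, the kernel of the differential of $X\mapsto XX^T$ is tangent to the $O(d)$-orbit, as one checks at a diagonal matrix. After composing with a family of rotations, we may thus assume that $X_\varepsilon(T_\varepsilon)$ has zero derivative.

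Let $W=\partial_\varepsilon X_\varepsilon$ and $c=\partial_\varepsilon T_\varepsilon$ at $\varepsilon=0$, and put $\eta=W+c\dot X$. Then $\eta$ solves the linearization of \eqref{eq:newton}, and
\[
\eta(T)=0,\qquad\eta(0)=W(0),\qquad\dot\eta(0)=c\,\nabla U(X(0)).
\]
Since the energy is fixed, $\langle\eta(0),\dot\eta(0)\rangle=0$. Integration by parts shows that the second variation of the action vanishes on $\eta$. That is,
\[
\int_0^T\big(|\dot\eta|^2-\langle\eta,A\eta\rangle\big)dt
+3\sum_{i<j}\int_0^T\frac{m_im_j}{r_{ij}^5}\big(X^Te_{ij}\cdot\eta^Te_{ij}\big)^2dt=0 .
\]
The first integral is nonnegative by \eqref{eq:hardy2}. Hence $X^Te_{ij}\cdot\eta^Te_{ij}$ vanishes identically for every pair. At $t=0$ this says that all the initial squared distances have zero derivative. So $d\Phi$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:fall} the syzygy map is defined on all of $\cZ^\circ$. By Lemma \ref{lem:cont} and Proposition \ref{prop:homeo}, $\Phi$ maps $\cZ$ homeomorphically onto a closed subset of $\partial\cC$. Let $\Omega=\Phi(\cZ^\circ)$.

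Every degenerate shape in $\cH$ equals $\Theta(B_0,t)$ for a unique $(B_0,t)\in\cF$. Either $B_0$ is degenerate, or $B_0\in\cZ^\circ$ and $t=T(B_0)$. Therefore
\begin{equation}\label{eq:image}
\Omega=(\cH\cap\partial\cC)\setminus\big\{\Theta(B_0,t):\ B_0\in\cZ\cap\partial\cC,\ 0\leq t\leq T(B_0)\big\}.
\end{equation}
In words, the syzygy map misses exactly the shapes that degenerate brake orbits reach up to their focal times. The removed set is closed and contains $\cZ\cap\partial\cC$, so $\Omega$ is open in $\partial\cC$. Together with Lemma \ref{lem:nondeg}, this proves (a).

The fall from the regular simplex ends in total collision, so the open set $\Omega$ contains $0$. The closure of $\Omega$ is $\Phi(\cZ)$. This set is disjoint from $\cZ=\Theta(\cZ\times\{0\})$, because $T>0$ and $\Theta$ is one-to-one. This proves (b).

Part (c) follows from Proposition \ref{prop:homeo}, since $\Theta(B_0,t)$ is nondegenerate exactly when $B_0\in\cZ^\circ$ and $t<T(B_0)$. Part (d) follows from Lemmas \ref{lem:fall} and \ref{lem:length}.
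\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:allbutone}]
On an open interval without degenerations the solution is disconjugate, with $S=\dot XX^{-1}$. By Lemma \ref{lem:hardy}, such an interval has length at most $T_h$. A closed interval without degenerations lies in a longer open one, so the first assertion follows.

Suppose that there is no degeneration in the maximal interval $(a,b)$. Then $b-a\leq T_h$. Fix $c\in(a,b)$. For $t\geq c$ we have $S(t)\leq S(c)$, and so
\[
\dot I=2\langle X,SX\rangle\leq2|S(c)|\,I .
\]
Hence $I$ and $\dot I$ are bounded above on $[c,b)$. By \eqref{eq:LJ}, $|\dot X|^2$ is integrable there. Reversing time, we conclude that $X\in H^1([a,b])$. The limits $X(a)$ and $X(b)$ are collisions. By hypothesis they are total collisions, so $X(a)=X(b)=0$.

Let $\rho X_*$ be the homothetic solution that leaves total collision at time $a$ and returns at time $b$. It also belongs to $H^1$ and is disconjugate on $(a,b)$. Proposition \ref{prop:min} applies to the two solutions in either order, so they have the same shape at all times. Thus $X=\rho X_*R$ for a smooth path $R(t)\in O(d)$.

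Put $G=X_*^TX_*$ and $\Lambda=\dot RR^T$. The matrix $\Lambda$ is antisymmetric, and the vanishing of the angular momentum reads $G\Lambda+\Lambda G=0$. Since $G$ is positive definite, $\Lambda=0$. So $R$ is constant and $X$ is homothetic.
\end{proof}

\begin{remark}
The time $T_h$ is within a factor $\sqrt2$ of the best possible one, because the homothetic simplex lives for a time $T_h/\sqrt2$.
\end{remark}

\section{The first syzygy of three bodies}

Let $n=3$. Triangles up to similarity form the closed disk $\{B\in\cC:\tr B=1\}$, whose boundary circle consists of the collinear shapes. Radial projection identifies $\cZ$ with this disk minus the three binary collisions $c_{12},c_{13},c_{23}$. The three rays $r_{ij}=0$ divide $\partial\cC$ into three open sectors. We say that a collinear shape has {\it type} $k$ if it is collision-free and body $k$ lies between the other two.

\begin{lemma}\label{lem:collinear}
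A fall from a collinear shape has no collision on $[0,T]$.
\end{lemma}

\begin{proof}
Label the bodies in their order on the line, and put $u=r_{12}$ and $v=r_{23}$. For a vector solution of $\ddot\xi=-A\xi$, the differences $p=\xi_2-\xi_1$ and $q=\xi_3-\xi_2$ satisfy
\[
\ddot p=-a_1p+b_1q,\qquad\ddot q=b_2p-a_2q .
\]
Here $a_1,a_2$ are functions of time, and
\[
b_1=m_3\big(r_{23}^{-3}-r_{13}^{-3}\big)>0,\qquad b_2=m_1\big(r_{12}^{-3}-r_{13}^{-3}\big)>0 .
\]
One solution is $(u,v)$. Let $(p,q)$ be the solution that starts at $(u(0),0)$ with zero velocity, and put $\alpha=p/u$ and $\beta=q/v$. Then
\[
\frac{d}{dt}(u^2\dot\alpha)=-b_1uv(\alpha-\beta),\qquad \frac{d}{dt}(v^2\dot\beta)=b_2uv(\alpha-\beta).
\]
The function $uv(\alpha-\beta)=pv-qu$ equals $u(0)v(0)\det Y$, so $\alpha-\beta>0$ on $[0,T)$. Hence $u^2\dot\alpha$ decreases strictly from $0$, and $v^2\dot\beta$ increases strictly from $0$. On $[T/2,T)$ we therefore have
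\[
\frac{d}{dt}(\alpha-\beta)\leq-c\,(u^{-2}+v^{-2})
\]
for some $c>0$. If there were a collision at $T$, then by \eqref{eq:holder} the right side would not be integrable. So $\alpha-\beta$ would tend to $-\infty$, which is impossible.
\end{proof}

\begin{corollary}
For any three positive masses, the noncollinear triangles whose falls end in a collision form three simple arcs. The arcs start at the equilateral triangle, are otherwise disjoint, and tend to $c_{12}$, $c_{13}$ and $c_{23}$. They cut the open disk into three cells. In the cell that borders on the collinear shapes of type $k$, the first syzygy has type $k$.

If the masses are equal, the first syzygy has type $k$ exactly when the side opposite to body $k$ is strictly the longest.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:collinear} and \eqref{eq:image}, the three closed rays $r_{ij}=0$ lie in $\Omega$. By Theorem \ref{thm:main}, their preimages $\Gamma_{ij}$ under $\Phi$ are simple arcs in the open disk. They meet only at $\Phi^{-1}(0)$, which is the equilateral triangle.

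By \eqref{eq:holder}, the distance $|X(T)-X(0)|$ is bounded uniformly over all falls. So, as the final shape goes to infinity along the ray $r_{ij}=0$, the initial triangle tends to $c_{ij}$ up to similarity. By the Jordan curve theorem, the three arcs cut the disk into three cells, each bordering on one open collinear arc.

The union of a cell and its collinear arc is connected, and $\Phi$ maps it into the complement of the collision rays. Hence the type of $\Phi$ is constant on this union. By Lemma \ref{lem:collinear}, it is the type of the collinear arc.

Now let the masses be equal. Exchanging bodies $i$ and $j$ commutes with $\Phi$ and fixes each point of the ray $r_{ij}=0$. Since $\Phi$ is one-to-one, the exchange fixes each point of $\Gamma_{ij}$. Thus $\Gamma_{ij}$ is the segment $r_{ik}=r_{jk}\geq r_{ij}$. These three segments consist precisely of the triangles with no strictly longest side, and the last assertion follows.
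\end{proof}

\end{document}
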